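\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\e{\varepsilon}
\def\1{\mathbf{1}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Cube-root fluctuations of the level sets for Fisher-KPP equations in isotropic random media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Fisher-KPP equation in $\R^N$, $N\ge2$, with compactly supported initial data and a time-independent random growth rate. The growth rate is a function of an isotropic Gaussian field with finite range of dependence, and its supremum is less than twice its infimum. We prove that the level sets at time $t$ lie within distance $t^{1/3+o(1)}$ of a deterministic sphere. In the plane, for every fixed disorder strength below a positive threshold, the exponent $1/3$ is exact: the arrival time at $x$ has a mean delay of order $|x|^{1/3}$ and a variance of order $|x|^{2/3}$, and the thinnest centered annulus containing a level set has width $t^{1/3+o(1)}$. This is the Kardar-Parisi-Zhang fluctuation exponent. The proof uses no exact solvability.
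\end{abstract}


\section{Introduction and main results}\label{sec1}

This paper is about the shape of the invasion front for the equation
\be\label{eq:main}
\partial_tu=\Delta u+\mu(x)f(u),\quad t>0,\ x\in\R^N,\quad N\ge2,
\ee
when the growth rate $\mu$ is random. The function $f\in C^2([0,1])$ is of Fisher-KPP type:
$$f(0)=f(1)=0,\qquad f'(0)=1,\qquad 0<f(s)\le s\ \hbox{ for }0<s<1.$$
The initial condition $u_0:\R^N\to[0,1]$ is deterministic, continuous, compactly supported and not identically zero. The medium is
\be\label{defmu}
\mu(x)=\Phi(\e\,\xi(x)),\qquad\xi=\kappa*\mathcal W.
\ee
Here $\mathcal W$ is a white noise on $\R^N$, the kernel $\kappa\in C^\infty_c(B_{1/2})$ is radial and nonnegative with integral~$1$, and $\e>0$ is the strength of the disorder. The function $\Phi\in C^2(\R)$ is nondecreasing, has bounded derivatives, and satisfies
\be\label{mupm}
0<\mu_-\le\Phi\le\mu_+<2\mu_-.
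\ee

For $\gamma\in(0,1)$, the arrival time of the level $\gamma$ at $x$ is
$$T_\gamma(x):=\inf\{t>0:u(t,x)\ge\gamma\}.$$
For large $t$ we also set
$$X^+_\gamma(t):=\sup\{|x|:u(t,x)\ge\gamma\},\quad X^-_\gamma(t):=\inf\{|x|:u(t,x)\le\gamma\},\quad I_\gamma(t):=X^+_\gamma(t)-X^-_\gamma(t).$$
Thus $I_\gamma(t)$ is the width of the thinnest centered annulus containing the level set. It is the radial version of the diameter studied on the line by Hamel and Nadin~\cite{HN}. When $\mu$ is constant, $I_\gamma$ is bounded and $X^\pm_\gamma(t)$ lags behind $2\sqrt\mu\,t$ by a multiple of $\ln t$~\cite{B,G}. Our purpose is to find what replaces these two facts in a random medium. The first result holds in every dimension and for every $\e$. We write $\|\cdot\|_p$ for the norm of $L^p(\P)$.

\begin{thm}\label{th1}
Let $N\ge2$ and $\e>0$. There is a deterministic $c^*>0$ such that, for all $\gamma\in(0,1)$ and $p\in[1,\infty)$, there is $C>0$ with
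\be\label{main1}
\Big\|T_\gamma(x)-\frac{|x|}{c^*}\Big\|_p\le C|x|^{1/3}\quad\hbox{for all }|x|\ge1.
\ee
Moreover, almost surely, for every $\delta>0$,
\be\label{main2}
X^\pm_\gamma(t)=c^*t+O(t^{1/3+\delta})\quad\hbox{as }t\to+\infty.
\ee
\end{thm}

The main result is that~\eqref{main1} is sharp in the plane.

\begin{thm}\label{th2}
Let $N=2$ and $\Phi'(0)>0$. There is $\e_0>0$ such that, for every $\e\in(0,\e_0]$ and $\gamma\in(0,1)$, there are $c,C>0$ with
\be\label{main3}
c|x|^{1/3}\le\E\,T_\gamma(x)-\frac{|x|}{c^*}\le C|x|^{1/3}\quad\hbox{and}\quad c|x|^{2/3}\le\Var T_\gamma(x)\le C|x|^{2/3}
\ee
for all $|x|$ large enough.
\end{thm}

\begin{cor}\label{cor1}
Under the assumptions of Theorem~$\ref{th2}$, with $\e\in(0,\e_0]$, the following limits hold in probability as $t\to+\infty$:
$$\frac{I_\gamma(t)}{t^{1/3}}\to+\infty,\qquad\frac{\ln I_\gamma(t)}{\ln t}\to\frac13.$$
\end{cor}

Let us comment on these statements. The number $\e$ is fixed and does not tend to $0$ as $|x|$ or $t$ grows. So an arbitrarily weak disorder turns the logarithmic delay into a cube-root delay, and it makes the planar front rough with the exponent predicted for growing interfaces by Kardar, Parisi and Zhang~\cite{KPZ}. We expect Theorem~\ref{th2} to hold for all $\e>0$, but we do not prove this; smallness is needed only in Lemma~\ref{lem:diffusive}. We do not identify the limit law of $T_\gamma(x)$, and we do not claim that $1/3$ is optimal when $N\ge3$. The inequality $\mu_+<2\mu_-$ serves only in Lemma~\ref{lem:speed}, to keep the minimizer in the formula for $c^*$ away from the spectrum of $\Delta+\mu$.

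The same inequality governs the one-dimensional problem. Zlato\v s~\cite{Z} showed that it implies the existence of transition fronts on the line. When $\mu_+>2\mu_-$, such fronts may fail to exist~\cite{NRRZ}, and along sequences of times the diameters of the level sets can grow at least logarithmically in random media~\cite{CDS} and linearly in slowly varying media~\cite{HN}. Drewitz, Hanigk and Hartung~\cite{DHH} recently constructed media with growth $t^a$ for each $a\in(1/4,1)$, as well as unbounded diameters when $\mu_+=2\mu_-$. In these examples the solution builds up in a favorable region far ahead of the front. The mechanism behind Corollary~\ref{cor1} is different. It comes from the competition between many routes through the plane, and it selects a single exponent.

In stationary ergodic media, the existence of a spreading speed goes back to G\"artner and Freidlin~\cite{GF} for $N=1$ and to Lions and Souganidis~\cite{LS} for $N\ge2$. On the line, the front has Gaussian fluctuations of order $\sqrt t$ under suitable assumptions~\cite{DS}. For $N\ge2$, algebraic rates of homogenization are known for the related viscous Hamilton-Jacobi equations~\cite{AC}, but we know of no published determination of a fluctuation exponent for~\eqref{eq:main}. Whether pulled fronts follow the Kardar-Parisi-Zhang scaling has in fact been debated in the physics literature, see~\cite[Section~7.3]{vS}.

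The linear problem behind~\eqref{eq:main} is that of Brownian crossings of a random potential, developed by Sznitman~\cite{S} for Poissonian potentials. In that setting, W\"uthrich~\cite{W} bounded the planar fluctuation exponent from below by $1/5$, and martingale methods bound it from above by $1/2$. For its zero-temperature analogue, planar Riemannian first-passage percolation, a variance bound $|x|^{1-\delta}$ was obtained only recently by Basu, Sidoravicius and Sly~\cite{BSS}; see also~\cite{AB}. Lemmas~\ref{lem:conc} and~\ref{lem:tail} below show that, for the media of Theorem~\ref{th2}, the logarithm of the Green function has variance of order $|x|^{2/3}$.

Our starting point is an idea of Gu and Quastel~\cite{GQ}. They proved the invariance of Brownian motion under the white-noise KPZ equation by a Gaussian integration by parts. This produces an antisymmetric interaction between two directed polymers, and they exploited a cancellation which occurs once the polymers have met. Lemma~\ref{lem:ibp} is a form of their integration by parts. Here the paths are not directed and no invariant measure is explicit, and three further steps are needed. The first is a deterministic bound on the antisymmetric interaction for an arbitrary bounded positive potential (Lemma~\ref{lem:key}). The second is a lower bound on its mean in the plane (Lemmas~\ref{lem:palm} and~\ref{lem:diffusive}). The third is a comparison of the nonlinear and linear problems which loses only $O(|x|^{1/3})$ (Lemmas~\ref{lem:block} and~\ref{lem:nonlinear}). The balance between transversal increments and curvature is the classical one of~\cite{NP,C}, and the use of a stationary solution for the lower bound is in the spirit of~\cite{BQS}.


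\section{Proof of Theorem~\ref{th1}}\label{sec2}

We first estimate the Green function of the linearized equation (Lemmas~\ref{lem:key}-\ref{lem:speed}), and then return to~\eqref{eq:main}. For $\lambda>\mu_+$, let
$$V=\lambda-\mu\ge v_0:=\lambda-\mu_+>0,\qquad H=-\Delta+V,$$
and let $G$ denote both $H^{-1}$ and its kernel. With $\kappa_x=\kappa(\cdot-x)$, define
$$d(x,y)=d_\lambda(x,y):=-\ln\int\kappa_x\,G\kappa_y.$$
The constants $c,C>0$ are deterministic and uniform for $\lambda$ in compact subsets of $(\mu_+,+\infty)$. In $L^p$ bounds they may depend on $p$. We write $A\asymp B$ for $cB\le A\le CB$. A sum over a set $\Sigma\subset\R^N$ means a sum over a maximal $1$-separated subset of $\Sigma$.

Let $(W_t)$ be the Brownian motion with generator $\Delta$, with expectation $\mathbf E_x$, and let $\tau_y$ be its hitting time of $\overline{B_1(y)}$. The following standard facts come from the Harnack inequality, interior estimates and comparison with constant potentials. The function $d$ is symmetric and $C$-Lipschitz, and
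\be\label{G1}
c|x-y|-C\le d(x,y)\le C|x-y|+C,\qquad d(x,z)\le d(x,y)+d(y,z)+C,
\ee
\be\label{G2}
e^{-d(x,y)}\asymp\mathbf E_x\,e^{-\int_0^{\tau_y}V(W_t)dt}\asymp\int_{B_1(x)}G(\cdot,y).
\ee
Also $G(x,y)\ge ce^{-d(x,y)}$, and $G(x,y)\le Ce^{-d(x,y)}$ when $|x-y|\ge1$. For any $a\in\R^N$, the function $\phi=G\kappa_a\asymp e^{-d(a,\cdot)}$ satisfies
\be\label{G3}
\|\nabla\ln\phi\|_{C^{0,1/2}}\le C,\qquad\phi(y)\,e^{-d(x,y)}\le C\phi(x).
\ee
If an open set $U$ contains $B_1(x)\cup B_1(y)$, let $d_U(x,y)\ge d(x,y)$ be defined with the Dirichlet Green function of $U$. The strong Markov property and~\eqref{G2} give
\be\label{G4}
e^{-d(x,y)}\le e^{-d_U(x,y)}+C\sum_{z\in\partial U}e^{-d(x,z)-d(z,y)},
\ee
and likewise, if a closed set $\Sigma$ meets every path from $x$ to $y$,
\be\label{G5}
e^{-d(x,y)}\le C\sum_{z\in\Sigma}e^{-d(x,z)-d(z,y)}.
\ee

Given $\phi=G\kappa_a$, the functional derivative of $\ln\phi(x)$ with respect to $\mu(z)$ is
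\be\label{defrho}
\rho_x(z):=\frac{G(x,z)\,\phi(z)}{\phi(x)}.
\ee
This is the occupation density of a path going from $x$ to the source. Its integral over any unit ball is at most $C$. For two functions $g_1,g_2$ we write
$$(g_1\wedge g_2)(z,\zeta):=g_1(z)g_2(\zeta)-g_1(\zeta)g_2(z).$$
The overlap $\int\rho_x\rho_y$ may be as large as the length of the paths. The first lemma shows that its antisymmetric counterpart is always bounded.

\begin{lem}\label{lem:key}
For all $a,x,y\in\R^N$ and every realization of the medium,
$$\iint e^{-2d(z,\zeta)}\,|\rho_x\wedge\rho_y|(z,\zeta)\,dz\,d\zeta\le C.$$
\end{lem}

\begin{proof}
Let $g_1=G(x,\cdot)$, $g_2=G(y,\cdot)$ and $M(z,\zeta)=\min\{g_1(z)g_2(\zeta),g_1(\zeta)g_2(z)\}$. For $\zeta\notin\{x,y\}$, the function $M(\cdot,\zeta)$ is a minimum of two supersolutions, so $\nu_\zeta:=H_zM(\cdot,\zeta)$ is a nonnegative measure. Since $|g_1\wedge g_2|=g_1(z)g_2(\zeta)+g_1(\zeta)g_2(z)-2M$, we have
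\be\label{kato}
-H_z|g_1\wedge g_2|(\cdot,\zeta)\le2\nu_\zeta.
\ee
All the functions below decay exponentially, which justifies the integrations by parts.

We first bound these measures. Let $\psi(r,s)=rs(r-s)/(r+s)$ for $r,s>0$. Then
$$\partial_s\psi\ge-r,\qquad\partial_{ss}\psi\le0,\qquad\psi-s\,\partial_s\psi=\frac{2r^2s^2}{(r+s)^2}\ge\frac12\min(r,s)^2.$$
As $H\phi=\kappa_a$, the function $\Psi(z,\zeta)=\psi(\phi(z),\phi(\zeta))$ satisfies
$$H_\zeta\Psi\ge\frac{v_0}2\min(\phi(z),\phi(\zeta))^2-\phi(z)\kappa_a(\zeta).$$
The function $H_zH_\zeta\Psi$ is antisymmetric and bounded by $C\phi(z)\phi(\zeta)$, while $M$ is symmetric. Therefore
$$0=\iint M\,H_zH_\zeta\Psi=\iint H_\zeta\Psi\ \nu_\zeta(dz)\,d\zeta.$$
Moreover $\int\phi\,d\nu_\zeta=\int\kappa_aM(\cdot,\zeta)\le\phi(x)g_2(\zeta)$ and $\int\kappa_ag_2=\phi(y)$. It follows that
\be\label{nubound}
\iint\min(\phi(z),\phi(\zeta))^2\,\nu_\zeta(dz)\,d\zeta\le\frac2{v_0}\,\phi(x)\phi(y).
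\ee

Next, fix $\zeta\notin B_1(x)\cup B_1(y)$. The function $v=(g_1\wedge g_2)(\cdot,\zeta)$ solves $Hv=0$ in $B_1(\zeta)$ and vanishes at $\zeta$. For $\delta\in(0,1)$, let $\chi=\delta^{-N}\kappa((\cdot-\zeta)/\delta)$ and $\Gamma=G\chi$, so that $ce^{-d(\cdot,\zeta)}\le\Gamma\le C_\delta e^{-d(\cdot,\zeta)}$ with $c$ independent of $\delta$. The convex function $\beta(s)=s^2/(1+s)$ satisfies $\beta'\le1$ and $s\beta'-\beta=s^2/(1+s)^2$. Hence
$$-H\beta(\Gamma)\ge\frac{v_0\,\Gamma^2}{(1+\Gamma)^2}-\chi\ge ce^{-2d(\cdot,\zeta)}-\chi.$$
Multiplying by $|v|$ and using~\eqref{kato}, we get
$$c\int e^{-2d(\cdot,\zeta)}|v|\le\int\chi|v|+2\int\Gamma^2d\nu_\zeta.$$
Since $v(\zeta)=0$, the interior gradient estimate gives $\int\chi|v|\le C\delta\int_{B_1(\zeta)}|v|$. We fix $\delta$ small enough to absorb this term in the left-hand side. By~\eqref{G3}, $\phi(\zeta)e^{-d(z,\zeta)}\le C\min(\phi(z),\phi(\zeta))$, and so
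$$\phi(\zeta)^2\int e^{-2d(z,\zeta)}|g_1\wedge g_2|(z,\zeta)\,dz\le C\int\min(\phi(z),\phi(\zeta))^2\,\nu_\zeta(dz).$$

For $\zeta\in B_1(x)\cup B_1(y)$ no cancellation is needed. By~\eqref{G1}-\eqref{G2}, $\int e^{-2d(\cdot,\zeta)}g_1\le Ce^{-d(x,\zeta)}$, and similarly for $g_2$. The left-hand side of the last display is thus at most $C\phi(x)\phi(y)(\rho_x+\rho_y)(\zeta)$. Integrating in $\zeta$ and using~\eqref{nubound}, we obtain
$$\iint\phi(\zeta)^2e^{-2d(z,\zeta)}|g_1\wedge g_2|\le C\phi(x)\phi(y).$$
By symmetry the same bound holds with $\phi(z)^2$ in place of $\phi(\zeta)^2$, hence also with $\phi(z)\phi(\zeta)$.
\end{proof}

We now bring in the randomness. Let $R=\kappa*\kappa$ be the covariance of $\xi$, which is supported in $B_1$, and let $D$ be the Malliavin derivative with respect to $\mathcal W$ (see~\cite{Nu}). For a functional $F$ of $\xi$, we denote by $F'$ its derivative with respect to $\xi$, so that $DF=\kappa*F'$. We call $F$ \emph{regular} if it is bounded and belongs to $\mathbb D^{1,2}$, and if $F'$ is a measure such that $\int(1+|z|)\,|F'|(dz)$ has a deterministic bound. The functionals we use are Lipschitz functions of Green functions and of values of $\xi$. They are Lipschitz along Cameron-Martin directions and their derivatives decay exponentially, so they are regular. If $F$ depends only on $\mu$, then
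$$F'=m\,\frac{\delta F}{\delta\mu},\qquad\hbox{where }m:=\e\,\Phi'(\e\xi),\quad|m|\le C\e.$$

\begin{lem}\label{lem:ibp}
Let $(\mathcal T_s)_{s\in\R}$ be a group of translations or rotations, with velocity field $b$. Let $F,Z$ be regular and $F_s=F(\xi\circ\mathcal T_s)$. Then $s\mapsto\E[ZF_s]$ is of class $C^1$ and
$$\frac d{ds}\E[ZF_s]=\E\,\omega(Z',F_s'),\quad\hbox{where }\ \omega(g_1,g_2):=\iint b(\zeta)\cdot\nabla R(\zeta-z)\,g_1(z)g_2(\zeta)\,dz\,d\zeta.$$
Furthermore,
\be\label{anti}
\omega(g_1,g_2)=\frac12\iint b(\zeta)\cdot\nabla R(\zeta-z)\,(g_1\wedge g_2)(z,\zeta)\,dz\,d\zeta.
\ee
\end{lem}

\begin{proof}
Let $z_n,f_n$ be the symmetric kernels of the chaos expansions of $Z,F$. Let $\mathcal U_sg=g\circ\mathcal T_{-s}$, a unitary group on $L^2(\R^N)$ with generator $\mathcal A=-b\cdot\nabla$. Then $\E[ZF_s]=\sum_nn!\,\langle z_n,\mathcal U_s^{\otimes n}f_n\rangle$. By symmetry of the kernels, the differentiated series is
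$$\sum_nn\,n!\,\big\langle z_n,(\mathcal A\otimes I^{\otimes(n-1)})\,\mathcal U_s^{\otimes n}f_n\big\rangle=\E\langle DZ,\mathcal ADF_s\rangle.$$
It converges uniformly in $s$ by the Cauchy-Schwarz inequality, since $\E\|DZ\|_{L^2}^2$ and $\E\|\mathcal ADF\|_{L^2}^2$ are finite. Convolution with $\kappa$ commutes with $\mathcal A$, so the right-hand side equals $\E\,\omega(Z',F_s')$. Finally, the kernel of $\omega$ is antisymmetric because $R$ is radial and $(b(\zeta)-b(z))\cdot(\zeta-z)=0$.
\end{proof}

Together, the two lemmas show that $d$ is at most as rough as a Brownian motion along spheres, whatever their radius.

\begin{lem}\label{lem:incr}
For all $a,x,y\in\R^N$ and $p<\infty$,
$$\|d(a,x)-d(a,y)\|_p\le C|x-y|^{1/2}+C\big||x-a|-|y-a|\big|.$$
\end{lem}

\begin{proof}
By stationarity and the Lipschitz continuity of $d$, we may assume that $a=0$ and $|x|=|y|=r\ge1$. Choose rotations $\mathcal T_s$ about $0$ with $|b(\zeta)|\le|\zeta|$ and $\mathcal T_tx=y$, where $0\le rt\le2|x-y|$. Let $F=d(0,x)$, so that $F_s=d(0,\mathcal T_sx)$. With $\phi=G\kappa_0$, the function $-F_s'$ is an average of the functions $m\rho_{x'}$ over $x'\in B_1(\mathcal T_sx)$. By~\eqref{G1}, these are bounded by $Ce^{-c|z|}$ for $|z|\ge Cr$. Therefore~\eqref{anti} and Lemma~\ref{lem:key} give $|\omega(F_{s'}',F_s')|\le Cr$ for all $s,s'$. Applying Lemma~\ref{lem:ibp} with $Z=(F_t-F_0)^{2k-1}$ and integrating over $s\in[0,t]$, we find
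$$\E(F_t-F_0)^{2k}\le C(2k-1)\,rt\ \E(F_t-F_0)^{2k-2}.$$
The result follows by induction on $k$.
\end{proof}

We will use Kolmogorov's criterion in the following form, after rescaling. Let $Z$ be a continuous process on a cube, a spherical cap, or a product of such sets, of unit size and dimension at most $N$. If $\|Z_a-Z_b\|_p\le A|a-b|^{1/3}$ with $p>3N$, then the oscillation of $Z$ has $L^p$ norm at most $CA$. From now on $p>3N$.

\begin{lem}\label{lem:add}
If $z_0\in[x,y]$ and $r=\min(|z_0-x|,|z_0-y|)$, then
$$\|d(x,z_0)+d(z_0,y)-d(x,y)\|_p\le C(1+r)^{1/3}.$$
\end{lem}

\begin{proof}
We may assume that $r=|z_0-x|\ge1$. By~\eqref{G1}, only an upper bound is needed. Let $S$ and $S'$ be the spheres through $z_0$ centered at $x$ and $y$. Two applications of~\eqref{G5} give
$$e^{-d(x,y)}\le C\sum_{z\in S}\sum_{\zeta\in S'}e^{-d(x,z)-c|z-\zeta|-d(\zeta,y)}.$$
The common tangent hyperplane separates the two spheres, so $|z-\zeta|\ge|z-z_0|^2/(2r)$. Hence, if $j\ge0$ and $|z-\zeta|\le2^jr^{1/3}$, both $z$ and $\zeta$ are within $3\cdot2^jr^{2/3}$ of $z_0$. Let $O_j$ be the supremum of $|d(x,z)-d(x,z_0)|+|d(\zeta,y)-d(z_0,y)|$ over these two caps. Lemma~\ref{lem:incr} and Kolmogorov's criterion give $\|O_j\|_{3p}\le C2^{j/2}r^{1/3}$. Using half of the term $c|z-\zeta|$ to sum over $\zeta$, we get
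$$d(x,z_0)+d(z_0,y)-d(x,y)\le Cr^{1/3}+\sum_{j\ge0}\big(O_j-c2^jr^{1/3}\big)_+.$$
Since $(O-s)_+\le O^3/s^2$, the $j$-th term has $L^p$ norm at most $C2^{-j/2}r^{1/3}$.
\end{proof}

By isotropy, $\E\,d(x,y)=\bar d(|x-y|)$ for a Lipschitz function $\bar d$, and $\bar d+C$ is subadditive. Let
$$\alpha=\alpha(\lambda):=\lim_{r\to+\infty}\frac{\bar d(r)}r,\qquad Y(x,y)=Y_\lambda(x,y):=d(x,y)-\alpha|x-y|.$$
Lemma~\ref{lem:add} gives $|\bar d(2r)-2\bar d(r)|\le C(1+r)^{1/3}$. Summing over dyadic scales yields
\be\label{bias}
|\E\,Y(x,y)|\le C(1+|x-y|)^{1/3}.
\ee
For $n=|x-y|\ge1$ and $s\ge2$, consider the ellipsoid
$$U_s=U_s(x,y):=\{z:|z-x|+|z-y|<n+sn^{1/3}\},$$
and let $Y^*_s$ be the supremum of $|Y(x,z)|+|Y(z,y)|$ over $z\in\overline{U_s}$. If $e=(y-x)/n$ and $x+r\nu\in\overline{U_s}$ with $r\ge0$ and $|\nu|=1$, then
\be\label{cone}
r|\nu-e|^2\le2sn^{1/3}.
\ee

\begin{lem}\label{lem:conc}
For $n=|x-y|\ge1$, one has $\|Y(x,y)\|_p\le Cn^{1/3}$. If in addition $2\le s\le n^{2/3}$, then
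$$\|Y^*_s\|_p\le Cs^{1/4}n^{1/3}\quad\hbox{and}\quad\P\big(d_{U_s}(x,y)>d(x,y)+1\big)\le Cs^{-3p/4}.$$
\end{lem}

\begin{proof}
By~\eqref{G1} and~\eqref{G4}, there is $C_0\ge2$ such that $d_{U_s}\le d+1$ in every medium when $s\ge C_0n^{2/3}$. Let $2\le s\le C_0n^{2/3}$, and set
$$\Lambda_n:=1+\sup_{|z|\le n}\frac{\|Y(0,z)\|_p}{(1+|z|)^{1/3}}<+\infty.$$
Lemma~\ref{lem:add} gives $\Lambda_{2n}\le C\Lambda_n$. For $r,r'\le(1+C_0)n$ and unit vectors $\nu,\nu'$, Lemmas~\ref{lem:add} and~\ref{lem:incr} and the Lipschitz continuity of $Y$ then give
$$\|Y(x,x+r\nu)-Y(x,x+r'\nu')\|_p\le C\Lambda_n|r-r'|^{1/3}+C(r|\nu-\nu'|)^{1/2}.$$
By~\eqref{cone} and Kolmogorov's criterion, the supremum of $|Y(x,\cdot)|$ over the part of $\overline{U_s}$ where $2^j\le r\le2^{j+1}$ has norm at most $C\Lambda_n2^{j/3}+C(sn^{1/3}2^j)^{1/4}$. Summing over $j$, and exchanging $x$ and $y$, we get
\be\label{Ystar}
\|Y_s^*\|_p\le C(\Lambda_n+s^{1/4})\,n^{1/3}.
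\ee
For $z\in\partial U_s$ we have $d(x,z)+d(z,y)-d(x,y)\ge\alpha sn^{1/3}-2Y^*_s$, and the sum in~\eqref{G4} has at most $Cn^N$ terms. So $d_{U_s}>d+1$ forces $Y^*_s\ge csn^{1/3}$, once $s$ exceeds a constant. Therefore, for all $s\ge2$,
\be\label{local}
\P(d_{U_s}>d+1)\le C\Big(\frac{\Lambda_n+s^{1/4}}s\Big)^p.
\ee

It remains to bound $\Lambda_n$. Let $t\ge2$ and $s=\min(t^{3/2},C_0n^{2/3})$. There is $w\perp y-x$ with $|w|\le C\sqrt s\,n^{2/3}$ such that $U_s$ and $U_s+w$ are at distance more than $1$. Then $d_{U_s}(x,y)$ and $d_{U_s+w}(x+w,y+w)$ are independent and have the same law. We move $(x,y)$ to $(x+w,y+w)$ in $C\sqrt s$ steps of length at most $n^{2/3}$, alternating between the two endpoints. Each step changes the distance between them by at most $n^{1/3}$. By Lemma~\ref{lem:incr},
$$\|d(x,y)-d(x+w,y+w)\|_{8p}\le Ct^{3/4}n^{1/3}.$$
If $\tilde d$ is an independent copy of $d=d(x,y)$, this bound and~\eqref{local} give
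$$\P\big(|d-\tilde d|>tn^{1/3}+2\big)\le4\,\P(d_{U_s}>d+1)+Ct^{-2p}\le C(\Lambda_nt^{-3/2})^p+Ct^{-9p/8}.$$
Integrating, $\|d-\E d\|_p\le\|d-\tilde d\|_p\le C\Lambda_n^{2/3}n^{1/3}$. We apply this to all lengths in $[1,n]$ and use~\eqref{bias}. This gives $\Lambda_n\le C\Lambda_n^{2/3}$, so $\Lambda_n\le C$.
\end{proof}

The next lemma defines $c^*$ by the Freidlin-G\"artner formula. Its proof combines Agmon's estimate~\cite{A} with the Hardy weight associated with two supersolutions, as in~\cite{DFP}.

\begin{lem}\label{lem:speed}
The function $\alpha$ is concave on $(\mu_+,+\infty)$. The infimum $c^*:=\inf_{\lambda>\mu_+}\lambda/\alpha(\lambda)$ is attained, and all minimizers belong to $[2\mu_-,4\mu_+]$.
\end{lem}

\begin{proof}
Concavity holds because $e^{-d_\lambda}$ is a Laplace transform in $\lambda$. Comparison with constant potentials gives $\sqrt{\lambda-\mu_+}\le\alpha(\lambda)\le\sqrt{\lambda-\mu_-}$. Hence $c^*\le2\sqrt{\mu_+}$, whereas $\lambda/\alpha(\lambda)>\sqrt\lambda>2\sqrt{\mu_+}$ for $\lambda>4\mu_+$.

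We claim that $\alpha(\lambda+s)^2\ge\alpha(\lambda)^2+s$ for $s>0$. Let $x=ne_1$, $\phi_0=G\kappa_0$, $\phi_1=G\kappa_x$ and $S=\frac12\ln(\phi_1/\phi_0)$. Then $H\sqrt{\phi_0\phi_1}\ge|\nabla S|^2\sqrt{\phi_0\phi_1}$, so $H\ge|\nabla S|^2$ as quadratic forms. For $\vartheta\in[0,\pi/2]$, the bounded Lipschitz function
$$\Theta(z)=S(z)\cos\vartheta+\sqrt s\,\min((z_1)_+,n)\sin\vartheta$$
satisfies $|\nabla\Theta|^2\le|\nabla S|^2+s$. The quadratic form of $e^\Theta He^{-\Theta}$ on real functions is that of $H-|\nabla\Theta|^2$. So for $s'>s$, the operator $e^\Theta(H+s')^{-1}e^{-\Theta}$ has norm at most $1/(s'-s)$ in $L^2$. Since $S(x)-S(0)=d_\lambda(0,x)+O(1)$, we get
$$d_{\lambda+s'}(0,x)\ge d_\lambda(0,x)\cos\vartheta+n\sqrt s\,\sin\vartheta-C_{s,s'}.$$
The claim follows by letting $n\to+\infty$, then $s'\to s$, and optimizing in $\vartheta$.

Now let $\mu_+<\lambda<2\mu_-$ and $\beta=\lambda-\alpha(\lambda)^2\ge\mu_-$. The function $t\mapsto t/\sqrt{t-\beta}$ is strictly decreasing on $(\beta,2\beta]$. By the claim, $2\mu_-/\alpha(2\mu_-)\le2\mu_-/\sqrt{2\mu_--\beta}<\lambda/\alpha(\lambda)$.
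\end{proof}

Fix a minimizer $\lambda^*$, and set
$$J:=\Big[\frac{\mu_++2\mu_-}2,\,5\mu_+\Big],\qquad g(\lambda):=\frac\lambda{c^*}-\alpha(\lambda).$$
The function $g$ is convex and nonnegative. It vanishes at $\lambda^*$, is positive at both ends of $J$, and is Lipschitz on $J$. As $e^{\lambda^*t}G\kappa_0$ (with $\lambda=\lambda^*$) is a supersolution of~\eqref{eq:main}, we have
\be\label{super}
u(t,x)\le Ce^{\lambda^*(t-|x|/c^*)-Y_{\lambda^*}(0,x)},\quad\hbox{hence}\quad T_\gamma(x)\ge\frac{|x|}{c^*}+\frac{Y_{\lambda^*}(0,x)}{\lambda^*}-C.
\ee

In the other direction we start from a rough bound. Let $E,E'\ge1$ and suppose that $u(t_0,\cdot)\ge e^{-E}$ in $B_1(a)$. Then, in $B_1(b)$,
\be\label{rough}
\left\{\begin{array}{ll}
u(t,\cdot)\ge e^{-E'} & \hbox{for all }t\ge t_0+C\big(1+|a-b|+(E-E')_+\big),\\[3pt]
u(t,\cdot)>\gamma & \hbox{for all }t\ge t_0+C_\gamma+C\big(|a-b|+E\big).
\end{array}\right.
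\ee
Indeed, let $\varphi\le1$ be the principal Dirichlet eigenfunction of a large fixed ball. For a small fixed $s_0$ and any $\delta>0$, the function $\min(\delta e^{\mu_-t/4},s_0)\varphi$ is a subsolution. Moving its center by a unit distance costs a bounded time. Lastly, the solution of $\partial_tv=\Delta v+\mu_-f(v)$ starting from $s_0\varphi$ tends to $1$ locally uniformly~\cite{AW}.

To reach the speed $c^*$, we must follow paths along which the solution stays small, since elsewhere the reaction saturates. We cut the way into blocks. On each block we show that a path can be made to arrive early or late, as we wish, at a low cost.

Let $A$ be a large constant and then $\delta_0\le1/A$ a small one. A \emph{block} is a pair of points $a,b$ at distance $\ell$, together with a number $K$ such that $\ell^{1/3}\le K\le\delta_0\ell$. In particular $\ell$ and $K$ are large. Define
$$[\lambda_-,\lambda_+]:=\Big\{g\le\frac{10K}\ell\Big\}\subset J,\qquad\lambda_0:=\frac{\lambda_-+\lambda_+}2,\qquad\theta:=\frac K{\lambda_+-\lambda_-}.$$
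Then $g(\lambda_\pm)=10K/\ell$ and $cK\le\theta\le C\ell$. Let $U=\{z:|z-a|+|z-b|<\ell+AK\}$. The block is \emph{good} if
$$|Y_\lambda(a,z)|+|Y_\lambda(z,b)|\le K/2\quad\hbox{for all }z\in\overline U\hbox{ and }\lambda\in\{\lambda_-,\lambda_0,\lambda_+,\lambda^*\}.$$

\begin{lem}\label{lem:block}
There are constants $C_1\ge101\lambda^*$ and $C_2$ with the following property. Suppose that a block is good, that $E\ge C_1\theta$, and that $u(t_0,\cdot)\ge e^{-E}$ in $B_1(a)$. Then each of the intervals $[-101\theta,-\theta]$ and $[\theta,101\theta]$ contains a number $s$ such that
$$u\Big(t_0+\frac\ell{c^*}+s+C_2K,\cdot\Big)\ge e^{-E+\lambda^*s}\quad\hbox{in }B_1(b).$$
\end{lem}

\begin{proof}
Let $\tau=\tau_a$, and let $\hat\tau$ be the minimum of $\tau$ and the exit time from $U$. Set
$$e_\lambda(z)=\mathbf E_z\,e^{\int_0^\tau(\mu(W_r)-\lambda)dr},$$
and let $Q_z^\lambda$ be the probability with density $e^{\int_0^\tau(\mu-\lambda)}/e_\lambda(z)$ with respect to the Brownian law. This is a Doob transform, so it has the strong Markov property. For the four values of $\lambda$, goodness and~\eqref{G2} give $\big|\ln e_\lambda(z)+\alpha(\lambda)|z-a|\big|\le K$ in $\overline U$. Define the progress and the lag of a path by
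$$P_r=|W_0-a|-|W_r-a|,\qquad S_r=r-\frac{P_r}{c^*}.$$
For $z\in U$ and a stopping time $\sigma\le\hat\tau$, we have $|P_\sigma|\le2\ell$, and the laws of the path stopped at $\sigma$ satisfy
\be\label{RN}
\Big|\ln\frac{dQ_z^{\lambda'}}{dQ_z^\lambda}-(\lambda-\lambda')S_\sigma-(g(\lambda)-g(\lambda'))P_\sigma\Big|\le4K.
\ee
By Markov's inequality,
\be\label{markov}
Q_z^\lambda\big((\lambda-\lambda')S_\sigma+(g(\lambda)-g(\lambda'))P_\sigma\ge5K\big)\le e^{-K}.
\ee
Taking $\lambda=\lambda_0$ and $\lambda'=\lambda_\pm$, and stopping when $|S|$ reaches $50\theta$, we obtain
\be\label{neutral}
Q_z^{\lambda_0}\Big(\sup_{r\le\hat\tau}|S_r|<50\theta\Big)\ge1-2e^{-K}\ge\frac12\quad\hbox{for all }z\in U.
\ee

We treat the interval $[-101\theta,-\theta]$. For the other one, exchange $\lambda_+$ with $\lambda_-$ and $S$ with $-S$ in this paragraph. Start from $b$, and let $\sigma$ be the minimum of $\hat\tau$ and the first time when $|S|=51\theta$. Apply~\eqref{markov} with $\lambda=\lambda_+$. The choice $\lambda'=\lambda_-$ shows that $\{S_\sigma\ge5\theta\}$ has probability at most $e^{-K}$. The choice $\lambda'=\lambda^*$ shows the same for $\{\sigma=\tau,\,S_\sigma\ge-\theta\}$, because $P_\tau=\ell-1$. So, with $Q_b^{\lambda_+}$-probability at least $1/2$,
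$$W_\sigma\in\partial U,\qquad\hbox{or}\qquad S_\sigma=-51\theta,\qquad\hbox{or}\qquad\sigma=\tau\hbox{ and }S_\sigma\le-\theta.$$
By~\eqref{RN}, this event has $Q_b^{\lambda_0}$-probability at least $\frac12e^{-50K}$. In the second case we continue the path and use~\eqref{neutral}. Thus, with $Q_b^{\lambda_0}$-probability at least $\frac14e^{-50K}$, either $\hat\tau<\tau$ or the event
$$\mathcal E=\Big\{\hat\tau=\tau,\ \ \sup_{r\le\tau}|S_r|\le101\theta,\ \ S_\tau\le-\theta\Big\}$$
occurs. As in~\eqref{G4}, $Q_b^{\lambda_0}(\hat\tau<\tau)\le C\ell^Ne^{K-\alpha(\lambda_0)AK}\le\frac18e^{-50K}$ if $A$ is large. Using~\eqref{RN} once more, we get $Q_b^{\lambda^*}(\mathcal E)\ge e^{-CK}$. Since $\theta\le C\ell\le CK^3$, there is $s\in[-101\theta,-\theta]$ such that $\mathcal E'=\mathcal E\cap\{|S_\tau-s|\le1\}$ also has $Q_b^{\lambda^*}$-probability at least $e^{-CK}$.

As $\alpha(\lambda^*)=\lambda^*/c^*$, this means that
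\be\label{weight}
\mathbf E_b\big[e^{\int_0^\tau\mu(W_r)dr}\,\1_{\mathcal E'}\big]\ge e^{\lambda^*s-CK}.
\ee
Let $v\le u(t_0+\cdot,\cdot)$ solve~\eqref{eq:main} with initial condition $e^{-E}\1_{B_1(a)}$, and let $t=\ell/c^*+s+2$. On $\mathcal E'$ we have $1\le t-\tau\le C$, hence $v(t-\tau,W_\tau)\ge ce^{-E}$. On the same event, the supersolution $Ce^{-E+\lambda^*t}G\kappa_a$ gives
$$v(t-r,W_r)\le Ce^{-E+\lambda^*(s+2-S_r)+K}\le e^{-K}\quad\hbox{for }0\le r\le\tau,$$
provided $C_1$ is large. Now $f(v)/v\ge1-Cv$ and $\tau e^{-K}\le C$. The Feynman-Kac formula stopped at $\min(\tau,t)$ and~\eqref{weight} therefore give $v(t,b)\ge e^{-E+\lambda^*s-CK}$. By the Harnack inequality, a bound of the same form holds in $B_1(b)$ at time $t+1$. The first line of~\eqref{rough} recovers the factor $e^{CK}$ in a time $CK$.
\end{proof}

\begin{lem}\label{lem:nonlinear}
For $n=|x|\ge1$ and $q\ge1$, with probability at least $1-Cq^{-3p/4}$,
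$$u(t,\cdot)>\gamma\ \hbox{ in }B_1(x)\quad\hbox{for all }t\ge\frac n{c^*}+Cqn^{1/3}.$$
\end{lem}

\begin{proof}
Let $k=\lceil6C_1/\lambda^*\rceil$. For $j\ge1$, call \emph{pieces} of rank $j$ the segment $[2^{-j-1}x,2^{-j}x]$ and its mirror image about $x/2$. Cut each of them into $k$ blocks with
$$\ell_j=\frac{2^{-j-1}n}k,\qquad K_j=q\,n^{1/12}\ell_j^{1/4}\ge\ell_j^{1/3},$$
and keep only the ranks for which $K_j\le\delta_0\ell_j$. The two uncovered ends of $[0,x]$ have length at most $Cqn^{1/3}$, and so do the shortest blocks. If no rank is kept, the lemma follows from~\eqref{rough}. By Lemma~\ref{lem:conc}, the probability that some block is not good is at most
$$C\sum_j\big(K_j\ell_j^{-1/3}\big)^{-3p/4}\le Cq^{-3p/4}.$$
Assume that all blocks are good. Since $g$ is convex and vanishes at $\lambda^*$, multiplying a level by $2^{3/4}$ multiplies the length of the sublevel set by a factor in $[1,2^{3/4}]$. So the values of $\theta$ on adjacent pieces differ by a factor at most $2$.

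By~\eqref{rough}, at a time $t_0\le Cqn^{1/3}$ we have $u\ge e^{-E}$ in the unit ball at the start of the first block, with $E=C_1\theta$. We apply Lemma~\ref{lem:block} to the successive blocks, replacing $E$ with $E-\lambda^*s$ each time. We choose $s<0$ if $E\le4C_1\theta$ and $s>0$ otherwise. Each step moves $E$ in the direction of $4C_1\theta$ by an amount in $[\lambda^*\theta,C_1\theta]$. Hence, if $E\in[C_1\theta,10C_1\theta]$ at the start of a piece, then $E\ge C_1\theta$ throughout the piece and $E\in[3C_1\theta,5C_1\theta]$ at its end. This allows us to start the next piece.

The sum of all the numbers $\lambda^*s$ is the initial value of $E$ minus the final one, and both values are at most $Cqn^{1/3}$. Also $\sum_jK_j\le Cqn^{1/3}$. So the last block is completed by the time $n/c^*+Cqn^{1/3}$, and we conclude with the second line of~\eqref{rough}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th1}$]
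Since $p$ is arbitrary, the estimate~\eqref{main1} follows from~\eqref{super} and Lemmas~\ref{lem:conc} and~\ref{lem:nonlinear}. Let $\delta>0$. We apply the same bounds and the Borel-Cantelli lemma on the lattice $N^{-1}\Z^N$, and recall that $Y$ is Lipschitz. Almost surely, for all $|x|$ large enough,
$$u(t,x)<\gamma\ \hbox{ if }t\le\frac{|x|}{c^*}-|x|^{1/3+\delta},\qquad u(t,x)>\gamma\ \hbox{ if }t\ge\frac{|x|}{c^*}+|x|^{1/3+\delta}.$$
As $u(t,\cdot)\to1$ locally uniformly, this gives~\eqref{main2}.
\end{proof}


\section{Proofs of Theorem~\ref{th2} and Corollary~\ref{cor1}}\label{sec3}

In this section $N=2$, $\Phi'(0)>0$, $\e\le1$ and $\lambda\in J$. The main task is to prove a converse of Lemma~\ref{lem:incr}. We do so for a stationary solution on the cylinder $\mathcal C=\R\times(\R/L\Z)$, $L\ge10$, where the medium is defined by~\eqref{defmu} with a white noise on $\mathcal C$. The facts~\eqref{G1}-\eqref{G5}, Lemma~\ref{lem:key}, and Lemma~\ref{lem:ibp} for translations hold on $\mathcal C$ with the same proofs. Until the end of Lemma~\ref{lem:diffusive}, all objects live on $\mathcal C$ and the constants do not depend on $\e,\lambda,L$, unless a subscript says so.

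Suppose that $v_1,v_2>0$ solve $Hv=0$ in $\{z_1>0\}$ and tend to $0$ as $z_1\to+\infty$. The maximum principle and the Harnack inequality on successive cross-sections show that the oscillation of $\ln(v_1/v_2)$ on $\{z_1\ge t\}$ is at most $C_Le^{-c_Lt}$ for $t\ge1$. Consequently, as $a_1\to-\infty$, the functions $G\kappa_a/G\kappa_a(0)$ converge to a positive solution
$$\phi=e^h$$
of $H\phi=0$ in $\mathcal C$ which tends to $0$ as $z_1\to+\infty$. Such a solution is unique up to a factor, so $\nabla h$ is a stationary field. By periodicity and comparison with exponentials,
$$\E\nabla h=-\alpha_Le_1,\qquad\sqrt{\lambda-\mu_+}\le\alpha_L\le\sqrt{\lambda-\mu_-}.$$
From now on $\rho_x$ is defined by~\eqref{defrho} with this $\phi$. The bounds~\eqref{G3} pass to the limit, and so does Lemma~\ref{lem:key} by Fatou's lemma. The oscillation bound, applied to $G(\cdot,z)/\phi$ and to its approximations, shows that $\rho_x(z)-\rho_y(z)$ decays exponentially as $z_1\to-\infty$, uniformly along the approximation. Each of the two terms decays exponentially as $z_1\to+\infty$. Hence $h(x)-h(y)$ is regular, and
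$$(h(x)-h(y))'=m\,(\rho_x-\rho_y).$$
For a regular $F$ and a bounded continuous random function $k$, we write $\partial_kF=\int k\,F'$.

\begin{lem}\label{lem:stein}
Let $z\in\mathcal C$, $b\in\R^2$, $Z=h(z+b)-h(z)+\alpha_Lb_1$, and
$$k(\eta)=\int_0^1\!\!\int b\cdot\nabla R(\zeta-\eta)\,m(\zeta)\,\rho_{z+sb}(\zeta)\,d\zeta\,ds.$$
Then $\E[FZ]=\E\,\partial_kF$ for every regular $F$, and
\be\label{stein}
|\partial_k(h(x)-h(y))|\le C\e^2|b|\ \hbox{ for all }x,y\in\mathcal C,\qquad\|Z\|_p\le C\e|b|^{1/2}.
\ee
Moreover, for every $M\ge1$,
\be\label{rhodecay}
\int_{\{\eta_1\ge-M\}}(1+|\eta|)\,\E\rho_0(\eta)\,d\eta\le C_M.
\ee
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:ibp} to the translates of $h(z)-h(z')$ by $sb$, $0\le s\le1$, and let $z_1'\to-\infty$. The white noise is mixing, so $h(z'+b)-h(z')$ converges weakly in $L^2(\P)$ to $-\alpha_Lb_1$. The function $|\nabla R|*\rho_{z'+sb}$ is bounded and tends to $0$ pointwise. This gives the identity. The first bound in~\eqref{stein} follows from~\eqref{anti} and Lemma~\ref{lem:key}. The second follows by taking odd powers of $Z$ for $F$.

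If $|\eta|\ge1$ and $\eta_1\ge-M$, then $\rho_0(\eta)\le C_M\min(1,e^{-c|\eta|+Z})$, where $Z$ corresponds to $z=0$ and $b=\eta$. Since $\P(Z\ge c|\eta|/2)\le C|\eta|^{-p/2}$, we obtain~\eqref{rhodecay}.
\end{proof}

The weight $|\rho_x\wedge\rho_y|$ is carried by the place where the paths from $x$ and $y$ merge. This place is selected by the medium, so the medium could be atypical there. The next lemma rules this out for small $\e$.

\begin{lem}\label{lem:palm}
For all $M\ge1$ and $x,y\in\mathcal C$,
$$\E\iint_{|z-\zeta|\le M}|\rho_x\wedge\rho_y|(z,\zeta)\,\Big(|\nabla h(z)+\alpha_Le_1|+\e|\xi(z)|\Big)\,dz\,d\zeta\le C_M\,\e^{1/3}.$$
\end{lem}

\begin{proof}
Write $\pi=|\rho_x\wedge\rho_y|$. Let $Z(z)$ be either $\xi(z)$, or $\e^{-1}(h(z+b)-h(z)+\alpha_Lb_1)$ for a fixed $b$ with $|b|\le1$. In both cases $\E[FZ(z)]=\E\,\partial_kF$ for all regular $F$, where $k=k_z$ satisfies
\be\label{kprop}
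|k(\eta)|\le Ce^{-d(z,\eta)}\frac{\phi(\eta)}{\phi(z)},\qquad|\partial_kZ(z)|\le C,\qquad\sup_{x',y'}|\partial_k(h(x')-h(y'))|\le C.
\ee
In the first case $k=R(\cdot-z)$. In the second case this is Lemma~\ref{lem:stein}, divided by $\e$.

Let $g_1=G(x,\cdot)$, $g_2=G(y,\cdot)$, and $z,\zeta\notin\{x,y\}$. By the resolvent identity,
$$\partial_k(g_1\wedge g_2)(z,\zeta)=\int m(\eta)k(\eta)\Big[G(\eta,z)\,(g_1\wedge g_2)(\eta,\zeta)+G(\eta,\zeta)\,(g_1\wedge g_2)(z,\eta)\Big]d\eta.$$
Since $\pi(z,\zeta)=e^{h(z)+h(\zeta)-h(x)-h(y)}|g_1\wedge g_2|(z,\zeta)$, it follows from~\eqref{kprop} that, for $|z-\zeta|\le M$,
$$|\partial_k\pi(z,\zeta)|\le C\pi(z,\zeta)+C_M\int e^{-d(z,\eta)}\Big[G(\eta,z)\,\pi(\eta,\zeta)+G(\eta,\zeta)\,\pi(z,\eta)\Big]d\eta.$$
We integrate the first term in brackets over $z\in B_M(\zeta)$ and the second over $\zeta\in B_M(z)$. By~\eqref{G2} and Lemma~\ref{lem:key},
$$\iint_{|z-\zeta|\le M}\big(\pi+|\partial_{k_z}\pi|\big)\le C_M\iint e^{-2d}\,\pi\le C_M.$$
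Now take $F=\pi(z,\zeta)\tanh Z(z)$ and use $|Z|\le1+Z\tanh Z$. We obtain
$$\E\iint_{|z-\zeta|\le M}\pi(z,\zeta)\,|Z(z)|\,dz\,d\zeta\le C_M.$$
This settles the term $\e|\xi|$. For the other term, let $Z_i$ correspond to $b=\delta e_i$. By~\eqref{G3},
$$|\nabla h+\alpha_Le_1|\le C\delta^{1/2}+\e\delta^{-1}(|Z_1|+|Z_2|),$$
and we choose $\delta=\e^{2/3}$.
\end{proof}

We can now show that the transversal increments of $h$ are truly diffusive. Planarity enters through the identity~\eqref{cross}.

\begin{lem}\label{lem:diffusive}
There are $\e_0,r_0,c>0$ such that, if $\e\le\e_0$, $r\ge r_0$ and $L\ge4r$, then
$$\E|h(r'e_2)-h(0)|\ge c\,\e\sqrt r\quad\hbox{for some }r'\in(0,r].$$
\end{lem}

\begin{proof}
Fix $\chi,\psi\in C_c^\infty(-1,1)$ with $\int\chi=1$ and $\int(\psi')^2=1$. Set
$$\varphi_i(z)=r^{-1}\chi(z_1)\,\psi^{(i)}(z_2/r),\quad i=0,1,2,$$
so that $\varphi_i=r\,\partial_2\varphi_{i-1}$ and $\|\varphi_i\|_{L^1}\le C$. For $i=1,2$, define
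$$F_i=\int\varphi_ih,\qquad\varrho_i=\int\varphi_i(x)\rho_x\,dx,\qquad j_i=-\nabla\varrho_i+2\varrho_i\nabla h.$$
As $\int\varphi_i=0$, the functional $F_i$ is regular with $F_i'=m\varrho_i$, and $\varrho_i$ and $j_i$ decay exponentially at both ends of $\mathcal C$. From $H\phi=0$ and $H(\varrho_i/\phi)=\varphi_i/\phi$, we get
\be\label{divj}
\dv j_i=\varphi_i.
\ee
We also set
$$\Omega=\varrho_2\wedge\varrho_1,\qquad\mathcal B(\eta)=\E\int\Omega(z,z+\eta)\,dz.$$
The bounds of Lemmas~\ref{lem:key} and~\ref{lem:palm} hold for $\Omega$, by integration in $x$ and $y$.

Consider any sequence of parameters with $\e\to0$, $r\to+\infty$, $L\ge4r$, $\lambda\in J$ and $\alpha_L\to\bar\alpha$. We will show that, along a subsequence,
\be\label{limit}
\frac{\E F_2^2}{\e^2r}\longrightarrow\frac{\Phi'(0)^2}{4\bar\alpha}.
\ee
Since $\bar\alpha\le C$, this implies that $\E F_2^2\ge c\,\e^2r$ for all small $\e$ and large $r$. Now $F_2=\int\varphi_2(z)(h(z)-h(z_1e_1))\,dz$. By stationarity, there is then $r'\in(0,r]$ such that $\|h(r'e_2)-h(0)\|_2\ge c\,\e\sqrt r$. The lemma follows from~\eqref{stein} and H\"older's inequality.

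\smallskip
\emph{Step 1: the variance in terms of $\mathcal B$.} The derivative of $F_1$ under translations in the direction $e_2$ is $\int\varphi_1\partial_2h=-F_2/r$. By Lemma~\ref{lem:ibp},
$$\frac{\E F_2^2}r=-\frac12\,\E\iint m(z)m(\zeta)\,\partial_2R(\zeta-z)\,\Omega(z,\zeta)\,dz\,d\zeta.$$
We have $|m(z)m(\zeta)-\e^2\Phi'(0)^2|\le C\e^3(|\xi(z)|+|\xi(\zeta)|)$. So Lemma~\ref{lem:palm} gives
\be\label{step1}
\frac{\E F_2^2}{\e^2r}=-\frac{\Phi'(0)^2}2\int\mathcal B\,\partial_2R+o(1).
\ee

\emph{Step 2: $\mathcal B$ is linear in the limit.} Fix $M\ge1$. For fixed $z$, the function $\Omega(z,\cdot)/\phi$ solves $Hv=(\varrho_2(z)\varphi_1-\varrho_1(z)\varphi_2)/\phi$. Interior estimates and~\eqref{G3} give
\be\label{elliptic}
\|\Omega(z,\cdot)\|_{C^{1,1/2}(B_M(z))}\le C_M\int_{B_{M+1}(z)}|\Omega(z,\cdot)|+C_M\,\sigma(z),
\ee
where $\sigma(z)=(|\varrho_1(z)|+|\varrho_2(z)|)\sup_{B_{M+1}(z)}(|\varphi_1|+|\varphi_2|)$. By~\eqref{rhodecay}, $\E|\varrho_i(z)|\le C_M/r$ when $|z_1|\le M+2$. Therefore
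\be\label{sigma}
\E\int\sigma\le\frac{C_M}r.
\ee
Thus $\mathcal B$ is bounded in $C^{1,1/2}(B_M)$, and along a subsequence it converges in $C^1_{loc}(\R^2)$ to some $\bar{\mathcal B}$. By~\eqref{divj},
$$\dv_\zeta\big(-\nabla_\zeta\Omega+2\Omega\,\nabla h(\zeta)\big)=\varrho_2(z)\varphi_1(\zeta)-\varrho_1(z)\varphi_2(\zeta).$$
We test this equation against a smooth compactly supported function of $\zeta-z$, integrate in $z$ and take the expectation. The right-hand side tends to $0$ by~\eqref{sigma}. By Lemma~\ref{lem:palm} and the symmetry of $|\Omega|$, we may replace $\nabla h(\zeta)$ with $-\alpha_Le_1$ up to $o(1)$. Hence $\Delta\bar{\mathcal B}+2\bar\alpha\,\partial_1\bar{\mathcal B}=0$. The function $\bar{\mathcal B}$ is odd, because $\Omega$ is antisymmetric. So $\Delta\bar{\mathcal B}$ is odd and $\partial_1\bar{\mathcal B}$ is even, and both must vanish. It follows that $\bar{\mathcal B}(\eta)=\beta\,\eta_2$ for some $\beta\in\R$.

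\smallskip
\emph{Step 3: the slope $\beta$.} Write $v\times w=v_1w_2-v_2w_1$. We compute $\E\int j_2\times j_1$ in two ways. First, since $\int\nabla\varrho_2\times\nabla\varrho_1=0$,
$$\int j_2\times j_1=-2\int\nabla h(z)\times\nabla_\zeta\Omega(z,z)\,dz.$$
By~\eqref{elliptic}, \eqref{sigma} and Lemma~\ref{lem:palm}, we can again replace $\nabla h$ with $-\alpha_Le_1$. This gives
\be\label{way1}
\E\int j_2\times j_1=2\alpha_L\,\partial_2\mathcal B(0)+o(1)\longrightarrow2\bar\alpha\beta.
\ee
Second, the fields $j_i-r\varphi_{i-1}e_2$ are divergence-free and decay exponentially. They have zero flux through the cross-sections, so they admit bounded stream functions on $\mathcal C$. The integral of their cross product therefore vanishes, that is,
\be\label{cross}
\int j_2\times j_1=r\int\big(\varphi_0\,j_2-\varphi_1\,j_1\big)\cdot e_1.
\ee
Let $j=-\nabla\rho_0+2\rho_0\nabla h$ and $\bar\jmath=\E\,j\cdot e_1$, so that $\E\,j_i\cdot e_1=\varphi_i*\bar\jmath$. The divergence of $j$ is the Dirac mass at $0$, and $j\to0$ as $z_1\to+\infty$. Hence $\int\bar\jmath(z)\,dz_2=-\1_{\{z_1<0\}}$ for $z_1\ne0$. Moreover $|j(z)|\le C/|z|$ in $B_1$ and $|j|\le C\rho_0$ outside $B_1$. So~\eqref{rhodecay} gives $\int_{\{|z_1|\le2\}}|z_2|\,|\bar\jmath|\le C$. As $\iint\chi(s)\chi(s')\1_{\{s<s'\}}=1/2$, we deduce that
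$$r\int\varphi_l\,(\varphi_i*\bar\jmath)=-\frac12\int\psi^{(l)}\psi^{(i)}+O(1/r).$$
By~\eqref{cross}, $\E\int j_2\times j_1\to-\frac12\int\psi\psi''+\frac12\int(\psi')^2=1$. Comparing with~\eqref{way1}, we find $\beta=1/(2\bar\alpha)$. Finally $\int\eta_2\,\partial_2R=-1$, so~\eqref{step1} yields~\eqref{limit}.
\end{proof}

We return to the plane. From now on $\e\in(0,\e_0]$ and $\lambda\in J$ are fixed, and the constants may depend on $\e$. The notations $d$, $\alpha$ and $Y$ refer to $\R^2$, and $d^L$ refers to the cylinder.

\begin{lem}\label{lem:delay}
For all $|x|$ large enough, $\E\,Y(0,x)\ge c|x|^{1/3}$.
\end{lem}

\begin{proof}
Let $x=ne_1$. We couple the noises so that they agree on $\{|z_2|<L/2\}$. By~\eqref{G1} and~\eqref{G4}, $d^L\to d$ as $L\to+\infty$, locally uniformly and uniformly in the medium.

We first check that
\be\label{alphaL}
\liminf_{L\to+\infty}\alpha_L\ge\alpha.
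\ee
Stopping the Brownian motion on $\{z_1=0\}$ gives $\phi(x)\le C\sum_ye^{-d^L(x,y)}\phi(y)$, where $y$ runs over this cross-section. So, for small $\delta>0$,
$$h(x)-h(0)\le C+\sup_y\big(h(y)-h(0)-\delta|y|\big)+\ln\sum_ye^{\delta|y|-d^L(x,y)}.$$
The left-hand side has mean $-\alpha_Ln$, and the supremum has mean at most $C_\delta$ by~\eqref{stein}. As $L\to+\infty$, the last term converges boundedly to its planar version. There, the points $|y|\ge Cn$ are negligible by~\eqref{G1}, and $\E\max_{|y|\le Cn}|Y(x,y)|=o(n)$ by Lemma~\ref{lem:conc}. Its mean is thus at most $-\alpha n+C\delta n+o(n)$. Letting $n\to+\infty$ and then $\delta\to0$ proves~\eqref{alphaL}.

Let $e^{\tilde h}$ be the positive solution on $\mathcal C$ which tends to $0$ as $z_1\to-\infty$. By reflection, $\E\nabla\tilde h=\alpha_Le_1$. With $r,r'$ as in Lemma~\ref{lem:diffusive}, consider the centered variables
$$Z=h(r'e_2)-h(0),\qquad\tilde Z=\tilde h(r'e_2)-\tilde h(0).$$
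Let $\mathcal F_\pm$ be generated by the white noise in $\{\pm z_1>0\}$. The Gaussian Poincar\'e inequality, the bound $|DZ|\le C$ and~\eqref{rhodecay} give
$$\E\big(Z-\E[Z|\mathcal F_-]\big)^2\le\E\int_{\{z_1>0\}}|DZ|^2\le C\int_{\{z_1>-1\}}\E(\rho_0+\rho_{r'e_2})\le C.$$
The same holds for $\tilde Z$ and $\mathcal F_+$. Since $\mathcal F_-$ and $\mathcal F_+$ are independent, Jensen's inequality yields
\be\label{ZZ}
\E|Z+\tilde Z|\ge\E|Z|-C\ge c\sqrt r-C.
\ee

On the other hand, by~\eqref{G3}, the two quantities
$$P(y)=h(x)-h(y)+d^L(x,y)+C,\qquad\tilde P(y)=\tilde h(y)-\tilde h(x)+d^L(x,y)+C$$
are nonnegative. For $y_1=0$, both have mean $\E\,d^L(x,y)-\alpha_Ln+C$. Moreover
$$Z+\tilde Z=(\tilde P-P)(r'e_2)-(\tilde P-P)(0).$$
So $\E|Z+\tilde Z|\le4\sup_{0\le s\le r}\big(\E\,d^L(x,se_2)-\alpha_Ln\big)+C$. Let $L\to+\infty$. Using~\eqref{alphaL}, \eqref{ZZ}, the Lipschitz continuity of $\bar d$ and $|x-se_2|\le n+r^2/n$, we get
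$$c\sqrt r\le4\,\E\,Y(0,x)+\frac{Cr^2}n+C.$$
It remains to take $r=\delta n^{2/3}$ with $\delta$ small.
\end{proof}

The arrival time and $d_{\lambda^*}/\lambda^*$ may differ by a multiple of $|x|^{1/3}$. To bound the variance of $T_\gamma$ from below, we therefore need $Y$ to exceed every such multiple with positive probability.

\begin{lem}\label{lem:tail}
For every $K>0$, $\ \liminf_{|x|\to+\infty}\P\big(Y(0,x)\ge K|x|^{1/3}\big)>0$.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:conc} and~\ref{lem:delay} and the Paley-Zygmund inequality, there is $c_0>0$ such that
\be\label{PZ}
\P\big(Y(y,y')\ge2c_0|y-y'|^{1/3}\big)\ge2c_0\quad\hbox{for }|y-y'|\hbox{ large}.
\ee
Fix an integer $M$ with $c_0M^{2/3}\ge K+1$. Let $x=ne_1$ with $n$ large, and $\ell=n/M$. By Lemma~\ref{lem:conc}, there is $s$ independent of $n$ such that, with $U=U_s(0,x)$, the event
\be\label{event1}
d(0,z)+d(z,x)\ge\alpha n+(K+1)n^{1/3}\quad\hbox{for all }z\in\partial U
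\ee
has probability at least $1/2$.

Let $\delta\in(0,1)$. Cut each segment $\Sigma_i=U\cap\{z_1=i\ell\}$, $0\le i\le M$, into at most $C\sqrt s/\delta$ intervals of length at most $\delta n^{2/3}$. If $y$ lies on one segment and $y',y''$ on an adjacent one, then $\big||y-y'|-|y-y''|\big|\le C_{s,M}|y'-y''|^{1/2}$. By Lemma~\ref{lem:incr} and Kolmogorov's criterion, for two such intervals $\mathcal I\subset\Sigma_{i-1}$ and $\mathcal I'\subset\Sigma_i$, the oscillation of $d$ on $\mathcal I\times\mathcal I'$ has $L^p$ norm at most $C_{s,M}\,\delta^{1/2}n^{1/3}$. In view of~\eqref{PZ}, we can fix $\delta$ independent of $n$ so that each event
\be\label{event2}
d\ge\alpha\ell+c_0\ell^{1/3}\quad\hbox{on }\mathcal I\times\mathcal I'
\ee
has probability at least $c_0$.

The number of events~\eqref{event1}-\eqref{event2} is bounded independently of $n$. All of them are decreasing in $\xi$, since $\Phi$ is nondecreasing. A Gaussian field with nonnegative covariance is positively associated~\cite{P}. So the probability of their intersection is at least the product of their probabilities, and it is bounded from below.

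On this intersection, the strong Markov property at the successive lines $\{z_1=i\ell\}$ gives, with $y_0=0$ and $y_M=x$,
$$e^{-d_U(0,x)}\le C^M\sum_{y_1\in\Sigma_1,\dots,\,y_{M-1}\in\Sigma_{M-1}}\ \prod_{i=1}^Me^{-d(y_{i-1},y_i)}\le(Cn)^Me^{-\alpha n-(K+1)n^{1/3}}.$$
Together with~\eqref{G4} and~\eqref{event1}, this shows that $d(0,x)\ge\alpha n+Kn^{1/3}$ for $n$ large.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th2}$]
The upper bounds in~\eqref{main3} are contained in Theorem~\ref{th1}. The number $\e_0$ is uniform for $\lambda\in J$, so the previous lemmas apply with $\lambda=\lambda^*$. The lower bound on the mean follows from~\eqref{super} and Lemma~\ref{lem:delay}. Next, let $C_3$ be such that $\E\,T_\gamma(x)\le|x|/c^*+C_3|x|^{1/3}$. We use~\eqref{super} and Lemma~\ref{lem:tail} with $K=\lambda^*(C_3+2)$. For $|x|$ large, $T_\gamma(x)\ge\E\,T_\gamma(x)+|x|^{1/3}$ with probability bounded from below. Hence $\Var T_\gamma(x)\ge c|x|^{2/3}$.
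\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor1}$]
Take $\lambda=\lambda^*$. We claim that
\be\label{maxY}
n^{-1/3}\max_{|x|=n}Y(0,x)\to+\infty\quad\hbox{in probability as }n\to+\infty.
\ee
Fix distinct unit vectors $\nu_1,\dots,\nu_k$, and let $U^i=U_s(\sqrt n\,\nu_i,n\nu_i)$ with $s=n^{1/10}$. By Lemmas~\ref{lem:add} and~\ref{lem:conc}, $Y(0,n\nu_i)$ differs from
$$Y_i:=d_{U^i}(\sqrt n\,\nu_i,n\nu_i)-\alpha(n-\sqrt n)$$
by $o(n^{1/3})$ in probability. By~\eqref{cone}, a point of $U^i$ at distance $r$ from $\sqrt n\,\nu_i$ is within $(2rn^{13/30})^{1/2}=o(\sqrt n+r)$ of $(\sqrt n+r)\nu_i$. So for $n$ large the sets $U^i$ are at mutual distance more than $1$, and the variables $Y_i$ are independent. By Lemma~\ref{lem:tail}, for every $K$ there is $c_K>0$ such that
$$\limsup_{n\to+\infty}\P\Big(\max_{i\le k}Y(0,n\nu_i)\le Kn^{1/3}\Big)\le(1-c_K)^k.$$
Letting $k\to+\infty$ proves~\eqref{maxY}.

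Now fix $K$ and let $n=c^*t-Kt^{1/3}$. By~\eqref{super} and~\eqref{maxY}, with probability tending to $1$, there is $x$ with $|x|=n$ and $u(t,x)<\gamma$. Hence $(c^*t-X^-_\gamma(t))/t^{1/3}\to+\infty$ in probability. On the other hand, Lemma~\ref{lem:nonlinear} at the point $ne_1$ shows that
$$\lim_{K\to+\infty}\ \liminf_{t\to+\infty}\ \P\big(X_\gamma^+(t)\ge c^*t-Kt^{1/3}\big)=1.$$
Therefore $I_\gamma(t)/t^{1/3}\to+\infty$ in probability. The second limit follows from this and~\eqref{main2}.
\end{proof}


\end{document}
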